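\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{introthm}{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
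\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}
\title{Abundance of Distinguished Automorphic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a product of definite unitary groups and $H$ any connected spherical subgroup. We prove that the number of automorphic representations of fixed level and weight at most $k$ with non-zero $H$-period is at least a constant times $k^b$, where $b$ is the exponent suggested by the relative Langlands program. The proof rests on a microlocal Nullstellensatz for $p$-adic Hecke operators.
\end{abstract}

\maketitle
\tableofcontents

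\section{Introduction}

Waldspurger \cite{Wal} expressed the square of the toric period of a quaternionic eigenform as a central $L$-value. Counting the forms with non-zero period thereby becomes a non-vanishing problem, of the kind that is treated by mollified moments \cite{IS}. Sakellaridis and Venkatesh \cite{SV} proposed a description of the forms with non-zero period over an arbitrary spherical subgroup. Their description is conjectural, and in general it is not known that these forms are as numerous as it suggests.

Let $G$ be a connected reductive group over $\QQ$ with $G(\RR)$ compact. Let $H\subseteq G$ be a connected $\QQ$-subgroup and $K\subseteq G(\bA_f)$ a compact open subgroup. An irreducible subrepresentation $\pi$ of the space of automorphic forms is \emph{distinguished} if
\[
\int_{H(\QQ)\backslash H(\bA)}\varphi(h)\,dh\neq0\quad\text{for some }\varphi\in\pi^K.
\]
Write $N(k)$ for the number of isomorphism classes of distinguished $\pi$ such that the highest weight of $\pi_\infty$ has norm at most $k$. Recall that $H$ is \emph{spherical} if a Borel subgroup $B\subseteq G_\CC$ has an open orbit on $(G/H)_\CC$. The expected growth of $N(k)$ can then be read off from the annihilator $\fm\subseteq\fg^*$ of the Lie algebra of $H$, by the following result \cite[\S\S6--7]{Kn}.

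\begin{introthm}[Knop]\label{thm:knop}
Suppose that $H$ is spherical and $G/H$ has rank $r$. Then $\CC[\fm]^H$ is the graded ring of invariants of a finite reflection group acting on $\CC^r$, the little Weyl group. In particular it is freely generated by homogeneous polynomials $f_1,\dots,f_r$. It is finite over the image of $\CC[\fg^*]^G$, and $(f_1,\dots,f_r)\colon\fm_\CC\to\CC^r$ is flat.
\end{introthm}

Put $b(G/H)=\sum_i\deg f_i$.

\begin{remark}
The number $b(G/H)$ is $r$ plus the number of reflections in the little Weyl group. It is therefore the dimension of a Borel subgroup of the dual group of $G/H$, when that group is defined. According to \cite{SV}, distinguished representations should be lifts from this dual group, subject to local conditions and to the non-vanishing of certain $L$-values. If those values are non-zero a positive proportion of the time, one expects $N(k)$ to have order $k^{b(G/H)}$.
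\end{remark}

We prove the lower bound in this expectation. By a \emph{definite unitary group} we mean $\Res_{F/\QQ}U(V)$, where $V$ is a totally definite hermitian space over a CM extension of a totally real field $F$.

\begin{introthm}[Corollary~\ref{cor:main}]\label{thm:intro}
Let $G$ be a product of definite unitary groups. For every connected spherical $\QQ$-subgroup $H$ and every level $K$,
\[
N(k)\gg k^{b(G/H)}\qquad(k\to\infty).
\]
\end{introthm}

Here are the exponents for some subgroups of $U(n)$ when $F=\QQ$. For general $F$ they are multiplied by $[F:\QQ]$.
\[
\begin{array}{c|c|c}
H&\deg f_i&b(G/H)\\ \hline
SO(n)&1,2,\dots,n&n(n+1)/2\\
Sp(2a),\ n=2a&1,2,\dots,a&a(a+1)/2\\
U(a)\times U(n-a),\ 2a\le n&2,4,\dots,2a&a(a+1)\\
U(n-1)&1,2&3
\end{array}
\]
There are $O(k^{\dim B})$ representations in all. So when $b(G/H)=\dim B$, as in the first row, the bound is sharp and a positive proportion of all representations are distinguished. When $b(G/H)<\dim B$, the distinguished representations are expected to form a thin family, often a non-tempered one. We obtain them without constructing any lift, and in this case we do not prove a matching upper bound.

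Theorem~\ref{thm:intro} is a special case of Theorem~\ref{thm:main}. The latter allows non-spherical $H$, and any $G$ whose $p$-adic Hecke algebra determines infinitesimal characters.

The proof is $p$-adic, for an auxiliary large prime $p$. We regard the period as a $p$-adic measure $P$. If few representations of weight at most $k$ are distinguished, then certain polynomials in Hecke operators, of degree much less than $k$, vanish on all of them. Such a polynomial sends $P$ to a measure that is exponentially small in $k$. On the other hand, we show that these polynomials generate the unit left ideal microlocally along $\fm$, with coefficients at most exponential in the degree. The two facts are incompatible. The exponent $\sum\deg f_i$ appears because, at suitable radii, the symbol of a Casimir element of degree $d$ splits into several pieces, of which $d$ are independent.

The closest earlier work is of two kinds. On the analytic side, distinguished representations can be produced by Poincar\'e series \cite{PSP}, and their sparseness has been used to prove lower bounds for sup norms \cite{BM}. Moments and quantitative non-vanishing in higher rank have been studied mainly for Gan--Gross--Prasad and Rankin--Selberg periods \cite{NV,MRY,Yang}. We know of no earlier lower bound of the expected order for general spherical subgroups.

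On the $p$-adic side, Iwasawa algebras have been used to bound multiplicities from above \cite{CE,Fu}. Infinitesimal characters in $p$-adic families were constructed in \cite{DPS,PQ}. The idea of splitting the symbol of a Casimir element into its coefficients is due to Sorgdrager \cite{Sor}, who used it to bound Gelfand--Kirillov dimensions for $\mathrm{GL}_2$ and quaternion units. We apply it to the tensor square of completed homology over the Hecke algebra. The resulting polynomials are the shifted invariants of Mishchenko and Fomenko \cite{MF}. Our gluing argument is modelled on the use of Koszul complexes in Taylor's functional calculus \cite{Tay}.

Several questions remain. Is $N(k)\ll k^{b(G/H)}$ for every spherical $H$? Does $N(k)/k^{b(G/H)}$ converge, and is the limit given by local conditions alone? Our constant is not explicit, and the method does not address these questions.

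Section~\ref{sec:setup} introduces the period measure, the exponent and the distribution algebras. Section~\ref{sec:count} contains the proof of the lower bound.

\subsection*{Notations}
The Lie algebras of $G$ and $H$ are $\fg$ and $\fh$, and $Z(\fg)$ is the centre of the enveloping algebra. Put $d=\dim G$ and $d'=\dim G/H$. Fix a basis $X_1,\dots,X_d$ of $\fg$ such that $X_{d'+1},\dots,X_d$ span $\fh$. Let $\xi_1,\dots,\xi_d$ be the corresponding coordinates on $\fg^*$, so that $\fm$ is defined by $\xi_{d'+1}=\dots=\xi_d=0$. Fix homogeneous generators $c_i$ of $\QQ[\fg^*]^G$, and let $C_i\in Z(\fg)$ be their symmetrizations.

Fix a finite set of primes $\Sigma\ni2$, large enough for the following to hold. The groups $H\subseteq G$ have reductive models over $\ZZ[1/\Sigma]$, whose Lie algebras have the above bases. The noncommutative polynomials defining the $C_i$ have coefficients in $\ZZ[1/\Sigma]$. Finally, $K=K_\Sigma\prod_{\ell\notin\Sigma}G(\ZZ_\ell)$. The letter $p$ denotes a prime outside $\Sigma$, and we fix an isomorphism $\CC\cong\overline\QQ_p$. Implied constants may depend on all these choices, but not on $k$.

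\section{Periods and $p$-adic Hecke operators}\label{sec:setup}

\subsection{The period as a measure}
Put $K_p=G(\ZZ_p)$ and $K_p'=H(\ZZ_p)$. Let $\Gamma\subseteq K_p$ and $\Gamma'\subseteq K_p'$ be the kernels of reduction modulo $p$. The group $K_p$ acts with finite stabilizers on the compact $p$-adic manifold
\[
\cY=G(\QQ)\backslash G(\bA_f)/K^p.
\]
As $\Gamma$ is torsion free, $\cY$ is a finite disjoint union of free orbits $y_1\Gamma,\dots,y_h\Gamma$. Let $\cH$ be the spherical Hecke algebra over $\ZZ_p$ at the primes outside $\Sigma\cup\{p\}$. It is commutative. It acts on functions on $\cY$, and by transposition on measures.

For a subspace $W\subseteq\QQ[G]$ stable under left translation, let $\cA(W)$ be the space of maps $\phi\colon G(\bA_f)/K\to W$ such that $\phi(\gamma g)(\gamma x)=\phi(g)(x)$ for $\gamma\in G(\QQ)$. These are algebraic modular forms as in \cite{Gr}. Put
\[
\phi_\infty(g)=\phi(g_f)(g_\infty),\qquad \phi_p(g)=\phi(g)(g_p).
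\]
The first formula identifies $\cA(\QQ[G])\otimes\CC$ with the automorphic forms of level $K$. The second identifies $\cA(W)\otimes\QQ_p$ with the functions $f$ on $\cY$ such that, for every $y$, the function $u\mapsto f(yu)$ on $K_p$ lies in $W\otimes\QQ_p$. Both identifications respect Hecke operators.

Since $H$ is reductive, we can embed $G/H$ as a closed orbit in a rational representation of $G$. Let $W_k\subseteq\QQ[G/H]$ consist of the restrictions of polynomials of degree at most $k$, and put $\cA_k=\cA(W_k)\otimes\QQ_p$.

Let $P$ be the image in $\cY/\Gamma'$ of the invariant probability measure on $H(\QQ)\backslash H(\bA_f)$. It is a non-zero finite sum of Dirac measures with rational coefficients, and it is invariant under $K_p'$. For $\phi\in\cA(W_k)$ and $x\in H(\bA)$, both $\phi_\infty(x)$ and $\phi_p(x_f)$ equal $\phi(x_f)(1)$. Hence $P(\phi_p)$ is the period of $\phi_\infty$.

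\begin{lemma}\label{lem:rank}
Let $\varrho(k)$ be the dimension of the space of linear forms on $\cA_k$ spanned by the $aP$ with $a\in\cH$. There is a constant $C$ such that $\varrho(k)\le N(Ck)$.
\end{lemma}
\begin{proof}
The Hecke algebra is diagonalizable on $\cA_k\otimes\overline\QQ_p$. So $\varrho(k)$ is the number of eigenspaces on which $P$ is non-zero. Each of them gives a distinguished representation with the same Hecke eigenvalues. Its weight occurs in $W_k$ up to duality, and so has norm $O(k)$.
\end{proof}

\subsection{The exponent}
Expand
\[
c_i(\xi+z\eta)=\sum_j c_{ij}(\xi,\eta)z^j\qquad(\xi,\eta\in\fg^*).
\]

\begin{definition}
Restrict the $c_{ij}$ to $\fm_\CC\times\fm_\CC$. The \emph{exponent} $e(G,H)$ is the maximal rank of their Jacobian matrix with respect to the first variable.
\end{definition}

The exponent depends only on the $G(\CC)$-conjugacy class of $H_\CC$. It can only increase when $H$ is replaced by a subgroup. The next proposition concerns only the compact groups $H(\RR)\subseteq G(\RR)$. Its proof is a version of Bolsinov's argument for the coadjoint representation \cite{Bol}.

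\begin{proposition}\label{prop:exponent}
If $H$ is spherical, then $e(G,H)=b(G/H)$.
\end{proposition}
\begin{proof}
We work over $\CC$ and write $d_i=\deg f_i$. By the finiteness in Theorem~\ref{thm:knop}, the $d(c_i|_\fm)$ and the $df_i$ span the same space at a general point of $\fm$. Thus $e(G,H)$ is the dimension of the span of the coefficients of
\[
df_i(\xi+z\eta)\in\fm^*[z],\qquad 1\le i\le r,
\]
for general $\xi,\eta\in\fm$. There are $\sum d_i$ coefficients, and we must show that they are independent. If $\dim\fm\le1$, then $H$ acts trivially on $\fm$ and this is clear. Assume $\dim\fm\ge2$.

We first show that the $df_i$ are independent outside a cone of codimension at least two. Otherwise their degeneracy locus contains an irreducible hypersurface $Z=\{w=0\}$. As $H$ is connected, the irreducible polynomial $w$ transforms by a character $\chi$ of $H$. Put $u=w$ if $\chi=1$, and $u=w\bar w$ otherwise, where the bar refers to the real structure of $\fm$. In the second case $\bar w$ transforms by $\chi^{-1}\ne\chi$, because $H(\RR)$ is compact and $H$ is connected. In both cases $u$ is invariant and vanishes to order one along $Z$. By flatness, $(f_1,\dots,f_r)|_Z$ has rank at least $r-1$ at a general point of $Z$. At that point $du$ is a non-zero combination of the $df_i$ that vanishes on the tangent space of $Z$. So the $df_i$ have rank $r$ there, a contradiction.

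It follows that the $df_i$ are independent at all non-zero points of a general plane $\langle\xi,\eta\rangle$. On the corresponding projective line they span a subbundle
\[
\mathcal K=\bigoplus_i\cO(1-d_i)\subseteq\fm^*\otimes\cO.
\]
Invariant polynomials separate the orbits of the compact group $H(\RR)$ on $\fm_\RR$, so a general orbit has codimension $r$. Therefore $\mathcal K$ is the kernel of the map $\fm^*\otimes\cO\to\fh^*\otimes\cO(1)$ dual to the infinitesimal action. The quotient bundle $\mathcal Q=(\fm^*\otimes\cO)/\mathcal K$ thus embeds in a sum of copies of $\cO(1)$. Its summands have degree at most one, so $H^1(\mathcal Q^\vee)=0$. Hence $\fm\to H^0(\mathcal K^\vee)$ is surjective. This map is the pairing with our $\sum d_i$ coefficients, which are therefore independent.
\end{proof}

\subsection{Distribution algebras}
The group $\Gamma$ is uniform, with ordered basis $\exp(pX_i)$. Put $b_i=[\exp(pX_i)]-1$. The elements of $\Lambda=\ZZ_p[[\Gamma]]$ are the series $\sum\lambda_\alpha b^\alpha$ with $\lambda_\alpha\in\ZZ_p$, where $b^\alpha=b_1^{\alpha_1}\cdots b_d^{\alpha_d}$. For rational $0<s<1$, put
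\[
v_s\Big(\sum\lambda_\alpha b^\alpha\Big)=\min_\alpha\big(v_p(\lambda_\alpha)+s|\alpha|\big),\qquad \|\cdot\|=p^{-v_s}.
\]
Let $D_s$ be the completion of $\Lambda[1/p]$. By \cite[\S4]{ST}, the norm is multiplicative, $\varprojlim_s D_s$ is the algebra of locally analytic distributions on $\Gamma$, and
\[
\gr D_s=\FF_p[\epsilon^{\pm1}][\xi_1,\dots,\xi_d]
\]
is commutative. Here $\epsilon$ and $\xi_i$ are the symbols of $p$ and $b_i$. We write $\sigma(u)$ for the symbol of $u\neq 0$, and give vectors and matrices the maximum norm. Similarly $\Lambda/p$, filtered by the order $\ord$ in the $b_i$, has graded ring $\FF_p[\xi]$.

The following lemma is a form of \cite[\S5]{Sor}. We will apply it to $\Gamma\times\Gamma$.

\begin{lemma}\label{lem:constant}
Let $J\subseteq\Lambda^n$ be a left submodule such that $\Lambda^n/J$ has no $p$-torsion. Let $\bar J\subseteq\FF_p[\xi]^n$ be spanned by the leading forms of $J/pJ$. For all sufficiently small $s$,
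\[
\gr(J[1/p])=\bar J[\epsilon^{\pm1}].
\]
\end{lemma}
\begin{proof}
Choose finitely many $\rho_i\in J$ whose reductions have leading forms generating $\bar J$, of degrees $n_i$. Suppose $sn_i<1$ for all $i$. Then these leading forms are the symbols of the $\rho_i$, which gives one inclusion.

Conversely, let $0\ne\rho\in J$. By completeness, $\bar\rho=\sum\bar u_i\bar\rho_i$ with $\ord\bar u_i+n_i\ge\ord\bar\rho$. Lift $\bar u_i$ to $u_i\in\Lambda$, lifting zero coefficients to zero. Then
\[
v_s(u_i\rho_i)\ge s\ord\bar\rho\ge v_s(\rho).
\]
We have $\rho-\sum u_i\rho_i=p\rho'$ with $\rho'\in J$ and $v_s(p\rho')\ge v_s(\rho)$. After $j$ repetitions we obtain $\rho\equiv\sum w_i\rho_i\pmod{p^j}$ with $v_s(w_i\rho_i)\ge v_s(\rho)$. Taking $j>v_s(\rho)$ shows that $\sigma(\rho)$ lies in the module generated by the $\sigma(\rho_i)$.
\end{proof}

Let $I$ be the augmentation ideal of $\ZZ_p[[\Gamma']]$. The left ideal $D_sI$ consists of the series in which every monomial involves one of $b_{d'+1},\dots,b_d$. Its symbols therefore lie in the prime ideal
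\[
\fp=(\xi_{d'+1},\dots,\xi_d)\subseteq\gr D_s.
\]
The non-zero elements of $D_s$ with symbol outside $\fp$ form an Ore set. Let $\cE$ be the completion of the localization at this set. Its norm is multiplicative and extends that of $D_s$, and $\gr\cE$ is the homogeneous localization of $\gr D_s$ at $\fp$. This is the usual algebraic microlocalization \cite[\S2.4]{AW}. As $\gr\cE$ is commutative and the norm is discrete, there is $\theta_0<1$ such that
\begin{equation}\label{eq:comm}
\|uw-wu\|\le\theta_0\|u\|\|w\|\qquad(u,w\in\cE).
\end{equation}

\begin{lemma}\label{lem:inj}
The map from $\Lambda[1/p]/\Lambda[1/p]I$ to the Banach $\cE$-module $Y=\cE/\overline{\cE I}$ is injective.
\end{lemma}
\begin{proof}
A non-zero class is represented by a non-zero series in $b_1,\dots,b_{d'}$. Its symbol is outside $\fp$, so it is a unit of $\cE$. If it lay in $\overline{\cE I}$, we would have $\|1-u^{-1}w\|<1$ for some $w\in D_sI$ and some $u\in D_s$ with $\sigma(u)\notin\fp$. Then $\sigma(u)=\sigma(w)\in\fp$, a contradiction.
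\end{proof}

\subsection{Infinitesimal characters}
The $\ZZ_p$-valued measures on $\cY$ form a free right $\Lambda$-module, with basis the Dirac measures at the $y_i$. So $\cH$ acts through a homomorphism $\cH\to\Mat_h(\Lambda)$. The measures on $\cY/\Gamma'$ are the column vectors $(\Lambda/\Lambda I)^h$, on which $\cH$ acts by the same matrices.

\begin{definition}\label{def:inf}
The Hecke algebra \emph{determines infinitesimal characters at $p$} if, for every $s$ and every $C\in Z(\fg)$, the scalar matrix $C$ lies in the closure of the image of $\cH[1/p]$ in $\Mat_h(D_s)$.
\end{definition}

The next proposition is essentially contained in \cite{DPS,PQ}. We derive it in the form that we need.

\begin{proposition}\label{prop:inf}
Let $G$ be a product of definite unitary groups. If $p\notin\Sigma$ splits completely in the corresponding CM fields, then the Hecke algebra determines infinitesimal characters at $p$.
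\end{proposition}
\begin{proof}
The Lie algebra $\fg\otimes\QQ_p$ is a product of general linear Lie algebras. It suffices to treat a central element $C$ coming from one factor $\mathfrak{gl}_n$. That factor corresponds to a place $w\mid p$ of one of the CM fields $E$. We use two results.

First, an automorphic representation $\pi$ with $\pi^K\ne0$ has an $n$-dimensional $p$-adic representation $\rho_\pi$ of the absolute Galois group of $E$. It is unramified outside $\Sigma\cup\{p\}$. At the remaining places split over the totally real subfield, its Frobenius polynomials are the usual Hecke polynomials of $\pi$. At $w$ it is Hodge--Tate with weights $\lambda_j+n-j$, up to the sign convention, where $\lambda$ is the corresponding component of the weight of $\pi$. This follows from base change \cite{Lab,Sh1} and \cite{CH}.

Second, the coefficients of the Sen polynomial are rigid analytic functions on the space of $n$-dimensional pseudocharacters of the absolute Galois group of $\QQ_p$ \cite[Theorem 1.1]{PQ}.

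A distribution on a compact submanifold of $\ZZ_p^m$ that kills all polynomials is zero, by Mahler expansion. Hence a distribution on $\cY$ that kills all the functions $\phi_p$ is zero. So the closure $\TT$ of the image of $\cH$ in $\Mat_h(\Lambda)$ is a compact ring that embeds continuously in $\prod_\pi\overline\QQ_p$. By the Chebotarev density theorem, the $\rho_\pi$ glue to a continuous determinant with values in $\TT$ \cite[Example 2.32]{Che}.

The kernel of $\TT\to\Mat_h(\FF_p)$ is topologically nilpotent, so $\TT$ is a finite product of profinite local rings. Restricting the determinant to the decomposition group at $w$ gives a continuous map $R^{\mathrm{ps}}\to\TT$, where $R^{\mathrm{ps}}$ is a finite product of noetherian pseudodeformation rings. The radical of $R^{\mathrm{ps}}$ maps to topologically nilpotent elements of every $\Mat_h(D_s)$. Therefore every analytic function on the rigid generic fiber of $R^{\mathrm{ps}}$ defines an element of $\Mat_h(\varprojlim_sD_s)$, which is a limit of elements of $\TT[1/p]$.

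The eigenvalue of $C$ on forms of weight $\lambda$ is a symmetric polynomial in the $\lambda_j+n-j$. Let $\kappa$ be the matrix defined by the same polynomial in the Sen weights. For every distribution $\mu$ on $\cY$, the distribution $(\kappa-C)\mu$ kills all the $\phi_p$. Hence $\kappa=C$. Finally, $v_s$ induces the profinite topology on $\Lambda$, so $\TT$ lies in the closure of the image of $\cH$ in $\Mat_h(D_s)$.
\end{proof}

\section{Counting distinguished representations}\label{sec:count}

Our aim in this section is the following bound, in which $H$ need not be spherical.

\begin{theorem}\label{thm:main}
Let $G$ be a connected reductive group over $\QQ$ with $G(\RR)$ compact, and let $H$ be a connected $\QQ$-subgroup. Suppose that the Hecke algebra determines infinitesimal characters at infinitely many primes. Then $N(k)\gg k^{e(G,H)}$ as $k\to\infty$.
\end{theorem}

\begin{remark}
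The proof of Proposition~\ref{prop:inf} uses only the existence of Galois representations whose Hodge--Tate weights determine the weight. The hypothesis of Theorem~\ref{thm:main} is therefore expected to hold for every $G$. We claim it only for products of unitary groups.
\end{remark}

Write $e=e(G,H)$. If $e=0$, the trivial representation suffices, so assume $e\ge1$. Choose $e$ of the $c_{ij}$ whose Jacobian on $\fm\times\fm$, with respect to $\xi$, has a non-zero maximal minor $\Delta(\xi,\eta)$. Fix a prime $p$ as in the theorem with $p>\deg\Delta$ and $\Delta\not\equiv0\pmod p$.

Write $\xi^{(p)}=(\xi_1^p,\dots,\xi_d^p)$. Let $\gamma_1,\dots,\gamma_e\in\FF_p[\xi]$ be the homogeneous polynomials $c_{ij}(\xi,\xi^{(p)})$ for the chosen indices. The substitution $\eta=\xi^{(p)}$ keeps the monomials of $\Delta$ distinct, so $\Delta(\xi,\xi^{(p)})\ne0$. In characteristic $p$ this is a Jacobian minor of the $\gamma_i|_\fm$. Hence
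\begin{equation}\label{eq:indep}
\gamma_1|_\fm,\dots,\gamma_e|_\fm\ \text{ are algebraically independent over }\FF_p.
\end{equation}

\subsection{Symbols determined by Hecke operators}
We first show that, to leading order, powers of the $\gamma_i$ are functions of finitely many Hecke operators. Put $R=\Mat_h(D_s)$. We identify elements of $D_s$ with scalar matrices, and elements of $\cH$ with their images in $R$.

\begin{lemma}\label{lem:two}
There exist $s$, elements $S_1,\dots,S_e\in D_s$ of norm $1$, and $a_1,\dots,a_l\in\cH$ with the following properties.
\begin{enumerate}
\item The symbols $\sigma(S_i)$ are algebraically independent over $\FF_p$ modulo $\fp$.
\item For each $i$ there are $U_1,\dots,U_l\in R\hot R$ such that
\[
\Big\|S_i\otimes1-1\otimes S_i-\sum_\nu U_\nu(a_\nu\otimes1-1\otimes a_\nu)\Big\|<1.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $R\hot R$ is the algebra of $h^2\times h^2$ matrices over the distribution algebra of $\Gamma\times\Gamma$. Write $\xi,\xi'$ for the two sets of variables in its graded ring. Let $J$ be the $p$-saturation of the left ideal of $\Mat_{h^2}(\ZZ_p[[\Gamma\times\Gamma]])$ generated by all $a\otimes1-1\otimes a$ with $a\in\cH$. Take
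\[
q=p^m,\qquad s=\frac1{q(p-1)},
\]
with $m$ so large that Lemma~\ref{lem:constant} applies to $J$.

We have $pX_n=\log(1+b_n)$. For our choice of $s$, exactly two terms of this series have minimal valuation, those of degrees $q$ and $pq$. Thus
\[
\sigma(p^{m+1}X_n)=\xi_n^q+\epsilon^{-1}\xi_n^{pq}.
\]
Let $c_i$ be an invariant that is non-zero modulo $p$. The symbol of $p^{(m+1)\deg c_i}C_i$ is then
\[
c_i\big((\xi_n^q+\epsilon^{-1}\xi_n^{pq})_n\big)=\sum_j\epsilon^{-j}c_{ij}(\xi,\xi^{(p)})^q.
\]
By Definition~\ref{def:inf}, $C_i\otimes1-1\otimes C_i$ lies in the closure of $J[1/p]$. Its symbol therefore lies in $\gr(J[1/p])=\bar J[\epsilon^{\pm1}]$. So the coefficient of each power of $\epsilon$ lies in $\bar J$. In particular, $\bar J$ contains the scalar matrices $\gamma_i(\xi)^q-\gamma_i(\xi')^q$.

The element $u_i=\epsilon^{-\deg\gamma_i}\gamma_i^{q(p-1)}$ of $\gr D_s$ has degree zero. Choose $S_i$ with symbol $u_i$. Then (1) follows from \eqref{eq:indep}. The difference $u_i(\xi)-u_i(\xi')$ is a multiple of $\gamma_i(\xi)^q-\gamma_i(\xi')^q$, so it is the symbol of an element of $J[1/p]$. This gives (2).
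\end{proof}

Fix these data from now on. Let $\BB$ be the closed unit polydisc over $\QQ_p$ with coordinates $T_1,\dots,T_l$, viewed as a Berkovich space. For an affinoid domain $\cU\subseteq\BB$, we give $\cO(\cU)$ its supremum norm.

\begin{lemma}\label{lem:local}
There is a finite cover of $\BB$ by rational domains $\cU_1,\dots,\cU_n$, together with polynomials $g_j,f_{j1},\dots,f_{je}\in\ZZ_p[T]$, with the following property. The function $g_j$ is invertible on $\cU_j$, and for all $i,j$ there are $U_\nu\in R\hot\cO(\cU_j)$ such that
\begin{equation}\label{eq:local}
\Big\|S_i-\frac{f_{ji}}{g_j}-\sum_\nu U_\nu(a_\nu-T_\nu)\Big\|<1.
\end{equation}
\end{lemma}
\begin{proof}
Let $x\in\BB$ have completed residue field $L$. Let $J_x$ be the closure of the left ideal of $R\hot L$ generated by the $a_\nu-T_\nu(x)$. We claim that for each $i$ there is $t_i\in L$ such that $S_i-t_i$ has distance less than $1$ from $J_x$.

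If $J_x=R\hot L$, take $t_i=0$. Otherwise $J_x$ contains no unit, so the class of $1$ in $(R\hot L)/J_x$ has norm $1$. This quotient is an $L$-Banach space of countable type. Hence there is a continuous $L$-linear form $\ell$ on it with $\ell(1)=1$ and norm as close to $1$ as we wish. It satisfies $\ell(ua_\nu)=T_\nu(x)\ell(u)$ for $u\in R$. The map $1\otimes\ell\colon R\hot R\to R\hot L$ therefore satisfies
\[
(1\otimes\ell)\big(U(a_\nu\otimes1-1\otimes a_\nu)\big)=(1\otimes\ell)(U)\cdot(a_\nu-T_\nu(x)).
\]
Applying it to Lemma~\ref{lem:two}(2) proves the claim, with $t_i=\ell(S_i)$.

The values at $x$ of rational functions in $T$ are dense in $L$. So, for some $g\in\ZZ_p[T]$ with $g(x)\ne0$, inequality \eqref{eq:local} holds at $x$ for all $i$, with $t_i=f_i/g$, $f_i\in\ZZ_p[T]$ and $U_\nu\in R\otimes\QQ_p[T,1/g]$. The space $R$ has an orthogonal basis over $\QQ_p$. Consequently the norm at a point varies continuously, and the norm over an affinoid domain is the maximum of the norms at its points. The inequalities thus hold over a rational neighborhood of $x$ on which $g$ is invertible. We conclude by compactness of $\BB$.
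\end{proof}

\subsection{Gluing over the polydisc}
The functions $f_{ji}/g_j$ need not agree on overlaps. We glue a consequence of \eqref{eq:local} instead. Call $\Phi\in\ZZ_p[t_1,\dots,t_e]$ \emph{primitive} if it is non-zero modulo $p$. If $\deg\Phi\le\delta$, put
\[
\Phi^{[j,\delta]}=g_j^\delta\,\Phi(f_{j1}/g_j,\dots,f_{je}/g_j)\in\ZZ_p[T].
\]
Substituting $a=(a_1,\dots,a_l)$ for $T$ gives a Hecke operator $\Phi^{[j,\delta]}(a)\in\cH$.

\begin{proposition}\label{prop:null}
There is a constant $C_0>1$ with the following property. For every $\delta\ge1$ and all primitive $\Phi_1,\dots,\Phi_n$ of degree at most $\delta$, there are $V_1,\dots,V_n\in\Mat_h(\cE)$ such that
\[
\sum_jV_j\,\Phi_j^{[j,\delta]}(a)=1,\qquad\|V_j\|\le C_0^\delta.
\]
\end{proposition}

For a rational domain $\cU\subseteq\BB$, put $\cE_\cU=\cE\hot\cO(\cU)$. This ring is a quotient of a Tate algebra over $\cE$. Such a Tate algebra is complete with noetherian graded ring, so $\cE_\cU$ is noetherian. In particular, submodules of finitely generated $\cE_\cU$-modules are closed \cite[Proposition 2.1]{ST}.

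Let $\Kos(\cU)$ be the Koszul complex of the commuting endomorphisms of the left $\cE_\cU$-module $\Mat_h(\cE_\cU)$ given by right multiplication by the $a_\nu-T_\nu$. Its differentials have closed image. We first describe its homology locally.

\begin{lemma}\label{lem:homology}
Let $\cU\subseteq\cU_j$. Each homology module of $\Kos(\cU)$ has a finite filtration by $\cE_\cU$-submodules with the following property. There is a constant $C$ such that, for every primitive $\Phi$ of degree at most $\delta$, the function $\Phi^{[j,\delta]}$ acts bijectively on each graded piece, with inverse of norm at most $C^\delta$.
\end{lemma}
\begin{proof}
Put $t_i=f_{ji}/g_j$, a central element of $\cE_\cU$. Let $\mathsf H_0$ be the homology in degree zero, with the quotient norm. For $u\in\Mat_h(\cE_\cU)$ we have
\[
(S_i-t_i)u=u(S_i-t_i)+(S_iu-uS_i).
\]
By \eqref{eq:local} and \eqref{eq:comm}, left multiplication by $S_i-t_i$ has operator norm less than $1$ on $\mathsf H_0$. The same is then true on every subquotient $Q$ of a finite sum of copies of $\mathsf H_0$, with the induced norm.

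Define $\Phi(S)$ using any ordering of the factors in each monomial. Then $\Phi(t)-\Phi(S)$ has norm less than $1$ on $Q$. By Lemma~\ref{lem:two}(1), $\Phi(S)$ has norm $1$ and symbol outside $\fp$. It is thus a unit of $\cE$ whose inverse also has norm $1$. It follows that $\Phi(t)$ is an isometric automorphism of $Q$. So $\Phi^{[j,\delta]}$ is invertible on $Q$, with inverse of norm at most $\|g_j^{-1}\|^\delta$.

It remains to filter the other homology modules by such subquotients. Let $F$ be a term of the complex and $Z\subseteq F$ the module of cycles. Let $\mathfrak a$ be the ideal generated by the variables in a polynomial ring that acts through the $a_\nu-T_\nu$. The Rees module $\bigoplus_m\mathfrak a^mF$ is finitely generated over a polynomial ring in $l$ central variables over $\cE_\cU$, which is noetherian. The Artin--Rees argument therefore gives $Z\cap\mathfrak a^mF\subseteq\mathfrak aZ$ for some $m$. Since $\mathfrak a$ kills Koszul homology, the homology at $F$ is a quotient of
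\[
Z/(Z\cap\mathfrak a^mF)\subseteq F/\mathfrak a^mF.
\]
Each $\mathfrak a^iF/\mathfrak a^{i+1}F$ is a quotient of a finite sum of copies of $\mathsf H_0$. This gives the filtration.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:null}]
Suppose that no constant works. For each integer $m\ge2$, choose $\delta_m$ and $\Phi_{1,m},\dots,\Phi_{n,m}$ for which the assertion fails with $C_0=m$. Put $\Psi_{j,m}=\Phi_{j,m}^{[j,\delta_m]}$. For a $\QQ_p$-Banach space $Q$, let
\[
\cF(Q)=\Big\{(x_m)\in\prod_m Q:\ \sup_m\|x_m\|^{1/\delta_m}<\infty\Big\}.
\]
By the open mapping theorem, $\cF$ preserves exact sequences of Banach spaces. It therefore commutes with the homology of complexes whose differentials have closed image.

If $Q$ is a Banach $\cO(\BB)$-module, then $\cF(Q)$ is a module over $\ZZ[z_1,\dots,z_n]$, where $z_j$ acts on the $m$-th term by $\Psi_{j,m}$. Call a bounded complex of $\ZZ[z]$-modules \emph{negligible} if its tensor product with the Koszul complex on $z_1,\dots,z_n$ is acyclic. This property is invariant under quasi-isomorphism. If two terms of a short exact sequence are negligible, so is the third. A complex is negligible if some $z_j$ acts bijectively on its homology.

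By Lemma~\ref{lem:homology}, $\cF(\Kos(\cU))$ is negligible whenever $\cU$ is an intersection of some of the $\cU_j$. By Tate's acyclicity theorem, the finite alternating \v Cech complex
\[
0\to\cO(\BB)\to\prod_j\cO(\cU_j)\to\prod_{j<j'}\cO(\cU_j\cap\cU_{j'})\to\cdots
\]
is exact. An exact complex of $\QQ_p$-Banach spaces splits, so it stays exact after taking the completed tensor product with $\Mat_h(\cE)$. We obtain a finite resolution of $\Kos(\BB)$ by finite products of the complexes $\Kos(\cU)$. Hence $\cF(\Kos(\BB))$ is negligible.

The $a_\nu$ commute and have norm at most $1$. Letting them act by right multiplication, the substitution $T\mapsto T+a$ is an automorphism of the module $\Mat_h(\cE)\langle T\rangle$. It identifies $\Kos(\BB)$, up to signs, with the Koszul complex on the variables $T_\nu$. Thus $\Kos(\BB)$ is a resolution of $\Mat_h(\cE)$, on which $T_\nu$ acts as right multiplication by $a_\nu$.

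So $\cF(\Mat_h(\cE))$ is negligible. In particular it is the sum of the images of the $z_j$. Apply this to the constant sequence $1$. We find a constant $C$ and matrices $V_{j,m}$ such that
\[
\sum_jV_{j,m}\Psi_{j,m}(a)=1,\qquad\|V_{j,m}\|\le C^{\delta_m}.
\]
For $m\ge C$ this contradicts our choices.
\end{proof}

\subsection{Norm estimates}
We now bound Hecke translates of $P$ from above. We measure them in the quotient norm of $(D_s/D_sI)^h$, which dominates the norm of $Y^h$.

\begin{lemma}\label{lem:small}
There are constants $C_1$ and $0<\theta<1$ such that, if $u\in\cH$ and $uP$ vanishes on $\cA_k$, then $\|uP\|\le C_1\theta^k$.
\end{lemma}
\begin{proof}
Put $\mu=uP$. This measure is invariant under $K_p'$, and it is bounded independently of $u$. Fix $y=y_i$, with stabilizer $\Theta\subseteq K_p$. Let $\mu_y$ be the corresponding coordinate of $\mu$, a measure on $\Gamma/\Gamma'$.

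For a continuous function $f$ on $K_p/K_p'$, let $f^\sharp$ be the function on $\cY$ that is supported on $yK_p$ and given there by
\[
f^\sharp(yx)=\sum_{\gamma\in\Theta}f(\gamma x).
\]
Define a measure $\bar\mu$ on $K_p/K_p'$ by $\bar\mu(f)=\mu(f^\sharp)$. By $K_p'$-invariance, its restriction to the open subset $\Gamma/\Gamma'$ is $[K_p':\Gamma']\,\mu_y$. If $f\in W_k$, then $f^\sharp\in\cA_k$, so $\bar\mu(f)=0$.

Our embedding of $G/H$ realizes $K_p/K_p'$ as a compact submanifold of a lattice $\ZZ_p^m$. Let $\mu'$ be the image of $\bar\mu$ on $\ZZ_p^m$. Its Mahler coefficients $\mu'\big(\binom x\alpha\big)$ are uniformly bounded, and they vanish for $|\alpha|\le k$. For every $0<\theta<1$, its Gauss norm therefore satisfies
\[
\sup_\alpha\Big|\mu'\Big(\binom x\alpha\Big)\Big|\,\theta^{|\alpha|}\ll\theta^k.
\]

There is a locally analytic retraction $\ZZ_p^m\to K_p/K_p'$: it exists locally, and local retractions can be patched along a partition into compact open sets. Pushing forward by it, restricting to $\Gamma/\Gamma'$ and dividing by $[K_p':\Gamma']$ gives a continuous map of spaces of locally analytic distributions. This map is independent of $u$ and $k$, and it sends $\mu'$ to $\mu_y$.

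The norm of $D_s/D_sI$ is a Gauss norm for the chart $\Gamma/\Gamma'\cong\ZZ_p^{d'}$, so it is continuous on the target. By Amice's theorem, the Gauss norms define the topology of the source. Hence $\|\mu_y\|$ is bounded by a constant times one fixed Gauss norm of $\mu'$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:main}}
Given $k$, let $\delta\ge1$ be the least integer such that
\[
\binom{\delta+e}{e}>\varrho(k).
\]
The left side is the dimension of the space of polynomials of degree at most $\delta$ in $e$ variables. So for each $j$ the linear map
\[
\Phi\longmapsto\big(\Phi^{[j,\delta]}(a)P\big)\big|_{\cA_k}
\]
has a non-zero element $\Phi_j$ in its kernel. We scale $\Phi_j$ to be primitive.

Apply the identity of Proposition~\ref{prop:null} to the image of $P$ in $Y^h$. Together with Lemma~\ref{lem:small}, this gives
\[
\|P\|_{Y^h}\le C_0^\delta\max_j\big\|\Phi_j^{[j,\delta]}(a)P\big\|\le C_1C_0^\delta\theta^k.
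\]
By Lemma~\ref{lem:inj}, the left side is a positive constant. Hence $\delta\gg k$ for large $k$. By the minimality of $\delta$,
\[
\varrho(k)\ge\binom{\delta-1+e}{e}\gg k^e.
\]
Theorem~\ref{thm:main} now follows from Lemma~\ref{lem:rank}. \qed

\begin{corollary}\label{cor:main}
Let $G$ be a product of definite unitary groups and $H$ a connected $\QQ$-subgroup.
\begin{enumerate}
\item If $H$ is spherical, then $N(k)\gg k^{b(G/H)}$.
\item If $e(G,H)=\dim B$, then $N(k)\asymp k^{\dim B}$, and a positive proportion of the automorphic representations of level $K$ and weight at most $k$ are distinguished.
\item The hypothesis of \textup{(2)} holds if $G=U(n)$ over $\QQ$ and $H_\CC$ preserves a non-degenerate quadratic form on $\CC^n$.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem~\ref{thm:main} applies by Proposition~\ref{prop:inf}, and (1) follows from Proposition~\ref{prop:exponent}.

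The number of representations of level $K$ and weight $\lambda$, counted with multiplicity, is at most a constant times the dimension of the representation of $G(\RR)$ with highest weight $\lambda$. By Weyl's dimension formula, the sum over all $\lambda$ of norm at most $k$ is $O(k^{\dim B})$. This gives (2).

In (3), $H_\CC$ is conjugate to a subgroup of $SO(n)_\CC$. By Proposition~\ref{prop:exponent},
\[
e(G,H)\ge b(U(n)/SO(n))=n(n+1)/2=\dim B.
\]
The reverse inequality follows from Theorem~\ref{thm:main} and the upper bound just proved.
\end{proof}

\begin{thebibliography}{MRY23}

\bibitem[AW13]{AW} K.~Ardakov and S.~Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. \textbf{178} (2013), 453--557.

\bibitem[Bol92]{Bol} A.~V. Bolsinov, \emph{Compatible Poisson brackets on Lie algebras and completeness of families of functions in involution}, Math. USSR-Izv. \textbf{38} (1992), 69--90.

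\bibitem[BM20]{BM} F.~Brumley and S.~Marshall, \emph{Lower bounds for Maass forms on semisimple groups}, Compos. Math. \textbf{156} (2020).

\bibitem[CE09]{CE} F.~Calegari and M.~Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. \textbf{170} (2009), 1437--1446.

\bibitem[Che14]{Che} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, Automorphic forms and Galois representations, Vol.~1, Cambridge Univ. Press, 2014.

\bibitem[CH13]{CH} G.~Chenevier and M.~Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. \textbf{1} (2013), 53--73.

\bibitem[DPS20]{DPS} G.~Dospinescu, V.~Pa\v{s}k\=unas and B.~Schraen, \emph{Infinitesimal characters in arithmetic families}, arXiv:2012.01041.

\bibitem[Fu24]{Fu} W.~Fu, \emph{Sharp bounds for multiplicities of Bianchi modular forms}, Ann. of Math. \textbf{200} (2024).

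\bibitem[Gro99]{Gr} B.~H. Gross, \emph{Algebraic modular forms}, Israel J. Math. \textbf{113} (1999), 61--93.

\bibitem[IS00]{IS} H.~Iwaniec and P.~Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. \textbf{120} (2000), 155--177.

\bibitem[Kno90]{Kn} F.~Knop, \emph{Weylgruppe und Momentabbildung}, Invent. Math. \textbf{99} (1990), 1--23.

\bibitem[Lab11]{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, On the stabilization of the trace formula, Int. Press, 2011.

\bibitem[MRY23]{MRY} P.~Michel, D.~Ramakrishnan and L.~Yang, \emph{Bessel periods on $U(2,1)\times U(1,1)$, relative trace formula and non-vanishing of central $L$-values}, arXiv:2309.08490.

\bibitem[MF78]{MF} A.~S. Mishchenko and A.~T. Fomenko, \emph{Euler equations on finite-dimensional Lie groups}, Math. USSR-Izv. \textbf{12} (1978), 371--389.

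\bibitem[NV21]{NV} P.~D. Nelson and A.~Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021), 1--209.

\bibitem[PQ25]{PQ} V.~Pa\v{s}k\=unas and J.~Quast, \emph{Infinitesimal characters and Lafforgue's pseudocharacters}, arXiv:2505.03544.

\bibitem[PSP08]{PSP} D.~Prasad and R.~Schulze-Pillot, \emph{Generalised form of a conjecture of Jacquet and a local consequence}, J. Reine Angew. Math. \textbf{616} (2008), 219--236.

\bibitem[SV17]{SV} Y.~Sakellaridis and A.~Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\bibitem[ST03]{ST} P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. \textbf{153} (2003), 145--196.

\bibitem[Shi14]{Sh1} S.~W. Shin, \emph{On the cohomological base change for unitary similitude groups}, appendix to W.~Goldring, \emph{Galois representations associated to holomorphic limits of discrete series}, Compos. Math. \textbf{150} (2014).

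\bibitem[Sor26]{Sor} R.~Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\mathrm{GL}_2$ and quaternion units}, arXiv:2602.08856.

\bibitem[Tay70]{Tay} J.~L. Taylor, \emph{The analytic-functional calculus for several commuting operators}, Acta Math. \textbf{125} (1970), 1--38.

\bibitem[Wal85]{Wal} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compos. Math. \textbf{54} (1985), 173--242.

\bibitem[Yan23]{Yang} L.~Yang, \emph{Relative trace formula, subconvexity and quantitative nonvanishing of Rankin--Selberg $L$-functions for $\mathrm{GL}(n+1)\times\mathrm{GL}(n)$}, arXiv:2309.07534.

\end{thebibliography}
\end{document}
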